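\documentclass[reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assump}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\dd}{\,\mathrm{d}}

\begin{document}

\title[A sharp uniqueness threshold for singular SPDE]{A sharp uniqueness threshold for weak solutions of singular stochastic PDE}
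\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Modelled distributions, energy solutions, stochastic Burgers equation, stochastic Navier--Stokes equations, uniqueness}

\begin{abstract}
The pathwise theories of singular SPDE give uniqueness among modelled distributions, that is, among objects with a prescribed local expansion. The martingale approach of Gon\c{c}alves and Jara asks for much less, namely that the mollified nonlinearity converges at a certain rate. Its uniqueness theory has so far rested on a Gaussian invariant measure. We show that the rate alone decides. We consider quadratic conservative equations on the torus, including stochastic Burgers systems with arbitrary coupling and the 3D Navier--Stokes equations with space-time white noise. For almost every realization of the noise, weak solutions are unique as soon as the rate exceeds $1/8$. No invariant measure, stationarity, time reversal or adaptedness is needed. The usual local solution has every rate below $1/2$. For the stochastic Burgers equation uniqueness fails at the rate $1/8$, so the threshold is sharp. As a consequence, energy solutions on the torus are unique in their original formulation.
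\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Notions of solution for nonlinear differential equations tend to come in a strong and a weak form. The strong form lives in a space in which the equation is a fixed point problem. The weak form is whatever survives a limiting procedure. One would then like to know how little has to be assumed about a weak solution in order to identify it with the strong one.

For singular stochastic PDE, the strong form is provided by the regularity structures of Hairer \cite{Hai14} and the paracontrolled calculus of Gubinelli, Imkeller and Perkowski \cite{GIP15}. There, a solution is by definition a modelled distribution: near every point it is a combination of explicit functionals of the noise, up to an error of prescribed order. Uniqueness is a statement about this class. The class was widened by Hairer and Labb\'e \cite{HL17}, who measure the error in Besov norms, and by Hensel and Rosati \cite{HR17}, who measure it in Triebel--Lizorkin norms. In both works the error only has to be small in an $L^p$ sense, while the model keeps its H\"older bounds. The expansion nevertheless remains a hypothesis. It must moreover describe the nonlinearity to positive order, since otherwise the reconstruction theorem does not single out a product. This leaves open whether a distribution which merely solves the equation has to be modelled.

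A weak form was proposed by Gon\c{c}alves and Jara \cite{GJ14} for the stochastic Burgers equation. Their \textit{energy solutions} solve a martingale problem in which the square of the solution is the limit of the squares of its mollifications, and this limit is required to be attained at a definite rate. Such solutions arise as scaling limits of particle systems. Their uniqueness was left open, and the difficulty of comparing two of them is pointed out in \cite[Sec.\ 2]{GP17b}. Gubinelli and Jara \cite{GuJ13} strengthened the notion by a condition on the time-reversed process, and Gubinelli and Perkowski \cite{GP18} proved uniqueness for the stronger notion by means of the Cole--Hopf transform. A later approach through the generator \cite{GP20,GPP24} also covers Burgers systems whose coupling satisfies the so-called trilinear condition. To our knowledge, all uniqueness results in this line use an explicit Gaussian invariant measure which controls the law of the solution. No such measure is available for a general coupling, or for the 3D Navier--Stokes equations with space-time white noise.

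In this paper, we remove the invariant measure from the theory and determine the exact rate at which weak solutions become unique. We first describe the equations and the notion of solution, then the results, and we close with an outline.

\subsection*{The equations}
Let $\T^d=(\R/2\pi\Z)^d$ and let $\xi$ be an $\R^m$-valued space-time white noise. We consider
\begin{equation}\label{eq:spde}
\partial_t u=\Delta u+\A(u\otimes u)+\sigma\xi,\qquad u(0)=u_0,
\end{equation}
for an $\R^m$-valued field $u$ on $[0,T]\times\T^d$, under the following standing assumption.

\begin{assump}\label{assump}
Both $\A$ and $\sigma$ are real Fourier multipliers in space whose symbols vanish at the origin.
\begin{itemize}
\item[i)] The operator $\A$ maps symmetric matrices to $\R^m$. Its symbol is smooth on $\R^d\setminus\{0\}$, homogeneous of degree one, and odd.
\item[ii)] The matrix $\sigma(\zeta)$ satisfies $|\sigma(\zeta)|\lesssim|\zeta|^{(3-d)/2}$, and $\sigma\sigma^*$ is an even function of $\zeta$.
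\end{itemize}
\end{assump}

For $d=1$ this covers the stochastic Burgers systems, or coupled KPZ equations,
\[
\partial_t u^a=\partial_x^2u^a+\sum_{b,c}\Gamma^a_{bc}\,\partial_x(u^bu^c)+\sum_b\sigma^a_b\,\partial_x\xi^b
\]
with arbitrary real constants $\Gamma^a_{bc}$ and $\sigma^a_b$. With the Leray projection $\mathbf P$ and $\A=-\mathbf P\operatorname{div}$, it covers the Navier--Stokes equations with space-time white noise for $d=3$, and with noise up to half a derivative rougher than white for $d=2$.

Throughout, $fg$ denotes the symmetrized tensor product, and we put
\[
\K f(t)=\int_0^te^{(t-s)\Delta}\A f(s)\dd s,\qquad X(t)=\int_0^te^{(t-s)\Delta}\sigma\xi(\mathrm ds),\qquad H(t)=e^{t\Delta}u_0 .
\]
We write $\C^\beta$ for the H\"older--Besov spaces on $\T^d$ and $\C^{\beta-}=\bigcap_{\eta>0}\C^{\beta-\eta}$. The process $X$ takes values in $\C^{-1/2-}$, and in general it is no better.

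\subsection*{Weak solutions}
Fix a real, compactly supported function $\varphi$ on $\R^d$ of bounded variation and with integral one. The indicator function of an interval, which is used in \cite{GJ14}, is allowed. For $n\geq1$, let $J_n$ be the convolution with $2^{nd}\varphi(2^n\cdot)$. Let $\Delta_j$, $j\ge0$, be the Littlewood--Paley blocks in space.

\begin{definition}\label{def:rate}
Let $r>0$ and $u_0\in\C^{-1/2-}$, and fix a realization of $X$. A function $u$ which belongs to $L^\infty([0,T];\C^{-1/2-\eta})$ for all $\eta>0$ is a \textit{solution of rate $r$} if the defects
\[
E_n=u-H-X-\K\big((J_nu)^2\big)
\]
satisfy, for every $\eta>0$,
\begin{equation}\label{eq:rate}
\|\Delta_jE_n\|_{L^2([0,T]\times\T^d)}\lesssim 2^{\eta n}\,2^{-r(n-j)},
\end{equation}
uniformly over all $n\geq1$ and all $0\leq j\leq n$.
\end{definition}

The definition involves no expansion of $u$, no filtration and no reference measure. The energy estimate of \cite{GJ14} corresponds to $r=1/2$. Our results are the following.
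\begin{itemize}\itemsep3pt
\item[i)] For almost every realization of the noise and every initial condition, there is at most one solution of rate $r>1/8$ (Theorem \ref{thm:unique}).
\item[ii)] For every $r<1/2$ there is a local solution of rate $r$. It is the limit of the classical solutions with smoothed noise (Theorem \ref{thm:exist}).
\item[iii)] The stochastic Burgers equation has distinct adapted solutions of rate $1/8$ with the same data (Theorem \ref{thm:nonunique}).
\end{itemize}
In particular, energy solutions on the torus are unique without the time reversal condition (Corollary \ref{cor:GJ}). We do not treat the real line, and for a general coupling we make no claim about global existence.

Let us explain the number $1/8$. Suppose that the difference of two solutions has size $K^{y-1/2}$ at a frequency $K$. Multiplied by $X$, it creates a flux of size $K^y$, which can drive a lower frequency $L$ to the size $L^{-1}K^y$. A chain of such transfers with $K=L^b$ sustains itself if $by-1=y-1/2$. It is compatible with \eqref{eq:rate} if $L^{y-1/2}\leq(L/K)^r$. Eliminating $b$, we arrive at
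\[
r\leq y-2y^2 .
\]
The right hand side is at most $1/8$, with equality for $y=1/4$ and $b=3$. For $r>1/8$ we turn this observation into a bootstrap, which shows that the difference of two solutions is modelled on the noise. Since \eqref{eq:rate} is an $L^2$ bound, it is modelled in an $L^2$ sense over H\"older data, which is the situation of \cite{HL17,HR17}. For $r=1/8$ we build the chain.

Several of our tools are borrowed. We express local expansions by paraproducts \cite{GIP15}; see \cite{MP20} for the relation to modelled distributions. Treating the singular resonant term as a random operator goes back to Gubinelli, Koch and Oh \cite{GKO24}. Estimating stochastic terms by the Poincar\'e inequality is due to Linares, Otto, Tempelmayr and Tsatsoulis \cite{LOTT24}; see also \cite{HS24}. Local strong solutions are known for the main examples \cite{Hai13,FH17,ZZ15}, so the new part of ii) is the rate. The construction in iii) is an iteration of convex integration type \cite{DS09}, in which the noise itself serves as the fast oscillation. For the 3D Navier--Stokes equations with white noise, non-unique solutions in a class of lower integrability were constructed by Hofmanov\'a, Zhu and Zhu \cite{HZZ23}.

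Section \ref{sec:harmonic} collects the deterministic tools, and Section \ref{sec:gauss} contains the only probabilistic input needed for uniqueness. Sections \ref{sec:unique}, \ref{sec:exist} and \ref{sec:nonunique} are devoted to i), ii) and iii). In Section \ref{sec:energy} we return to martingale problems.

\section{Tools from harmonic analysis}\label{sec:harmonic}

Fix a smooth, radial, non-increasing function $\chi$ with $\chi=1$ for $|\zeta|\leq1$ and $\chi=0$ for $|\zeta|\geq2$. Let $S_j$ be the multiplier with symbol $\chi(2^{-j}\cdot)$, and let $\Delta_0=S_0$ and $\Delta_j=S_j-S_{j-1}$. We use Bony's decomposition \cite[Ch.\ 2]{BCD11} in the form $fg=f\prec g+g\prec f+f\circ g$, where
\[
f\prec g=\sum_{k\geq3}S_{k-3}f\,\Delta_kg,\qquad f\circ g=\sum_{k\geq0}R_k(f,g),\qquad
R_k(f,g)=\sum_{\substack{i\vee i'=k\\|i-i'|\leq2}}\Delta_if\,\Delta_{i'}g .
\]
The $k$-th term of $f\prec g$ has frequencies between $2^{k-2}$ and $2^{k+2}$, and $\Delta_lR_k=0$ unless $l\leq k+3$.

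We write $\|\cdot\|_{p,q}$ for the norm of $L^p([0,T];L^q(\T^d))$ and call $2/p+d/q$ its \textit{index}. We abbreviate $\|\cdot\|_p=\|\cdot\|_{p,p}$, which has index $D/p$ with $D=d+2$. Let $B^\beta_p$ be the space with the norm
\[
\|f\|_{B^\beta_p}=\sup_{j\geq0}2^{j\beta}\|\Delta_jf\|_p ,
\]
and let $B^{\beta-}_p=\bigcap_{\eta>0}B_p^{\beta-\eta}$. In the last space the summability in $j$ is immaterial, so that the Besov and Triebel--Lizorkin scales give the same object.

\begin{lemma}\label{lem:schauder}
Let $1\leq p\leq p'\leq\infty$ and $1\leq q\leq q'\leq\infty$, and let $\mu$ and $\mu'$ be the indices of $\|\cdot\|_{p,q}$ and $\|\cdot\|_{p',q'}$. Then
\[
\|\Delta_j\K f\|_{p',q'}\lesssim2^{j(\mu-\mu'-1)}\|\Delta_jf\|_{p,q}.
\]
If $f$ vanishes outside $[T-\tau,T]$, the right hand side may be multiplied by $(4^j\tau)^c$ for any $0\leq c\leq1+1/p'-1/p$.
\end{lemma}

\begin{proof}
On the frequencies of $\Delta_j$, the operator $e^{t\Delta}\A$ maps $L^q$ to $L^{q'}$ with norm of order $2^{j+jd(1/q-1/q')}e^{-c_04^jt}$ for some $c_0>0$, cf.\ \cite[Lemmas 2.1, 2.2 and 2.4]{BCD11}. It remains to apply Young's inequality in time. In the second case only $t\leq\tau$ occurs.
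\end{proof}

The effect of the mollifier on the resonant term is described by the symmetric bilinear maps
\[
\Pi_{k,0}=R_k,\qquad \Pi_{k,n}(f,g)=2^{(n-k)_+}\big(R_k(f,g)-R_k(J_nf,J_ng)\big),\quad n\geq1 .
\]

\begin{lemma}\label{lem:kernel}
On every $L^q$, the operator norms satisfy
\begin{equation}\label{eq:moll}
\|J_n\Delta_k\|\lesssim1\wedge2^{n-k},\qquad\|(1-J_n)\Delta_k\|\lesssim1\wedge2^{k-n}.
\end{equation}
Furthermore, $\Pi_{k,n}(f,g)(x)=\iint\nu(y,y')f(x-y)g(x-y')\dd y\dd y'$ for a kernel $\nu$ on $\R^d\times\R^d$ with the following properties.
\begin{itemize}
\item[i)] On the support of $\hat\nu$ both frequencies are at most $2^{k+1}$, and at least $2^{k-3}$ if $k\geq3$.
\item[ii)] We have $\iint(1+2^k|y|+2^k|y'|)|\nu(y,y')|\dd y\dd y'\lesssim1$, uniformly over $k$ and $n$.
\item[iii)] The function $\zeta\mapsto\hat\nu(\zeta,-\zeta)$ is even.
\end{itemize}
\end{lemma}

\begin{proof}
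Let $|i-k|\leq2$, and call the $L^1$ norm with weight $1+2^k|y|$ the weighted mass. The kernel of $\Delta_i$ has bounded weighted mass. If $k\leq n$, the kernel of $(1-J_n)\Delta_i$ has weighted mass of order $2^{k-n}$ by the mean value theorem.

Now let $k>n$, where we may assume $i\geq1$. We write the kernel of $\Delta_i$ as the divergence of a kernel with weighted mass of order $2^{-k}$, and we move the derivative onto the mollifier. Its gradient is a measure with mass of order $2^n$, supported in a ball with radius of order $2^{-n}$. Hence the kernel of $J_n\Delta_i$ has mass of order $2^{n-k}$ and bounded weighted mass.

This proves \eqref{eq:moll} and ii). Property i) is clear. Property iii) holds since $\chi$ and $|\hat\varphi|^2$ are even.
\end{proof}

In particular, $\Pi_{k,n}$ obeys the same H\"older inequalities as $R_k$. The next lemma will be used to verify Definition \ref{def:rate}.

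\begin{lemma}\label{lem:criterion}
Let $0<r<1$ and $u\in B_\infty^{-1/2-}$. Assume that, for every $\eta>0$,
\begin{equation}\label{eq:block}
\|\Delta_l\K\Pi_{k,n}(u,u)\|_\infty\lesssim2^{\eta(k+n)}2^{-r(k-l)}
\end{equation}
uniformly over all $k,l,n\geq0$, and that
\begin{equation}\label{eq:bony}
u=H+X+2\K(u\prec u)+\sum_{k\geq0}\K R_k(u,u).
\end{equation}
Then $u$ is a solution of rate $r$.
\end{lemma}

\begin{proof}
We have
\[
E_n=2\K(u\prec u-J_nu\prec J_nu)+\sum_{k\geq0}2^{-(n-k)_+}\K\Pi_{k,n}(u,u).
\]
Let $l\leq n$. By \eqref{eq:moll} and Lemma \ref{lem:schauder}, the $l$-th block of the first term is of order $2^{2\eta l}2^{l-n}$. For $\eta<r$, that of the second term is of order $2^{2\eta n}2^{-r(n-l)}$.
\end{proof}

\section{Estimates for the linear solution}\label{sec:gauss}

Let $\bar X_k=\sum_{|i-k|\leq5}\Delta_iX$. For $\eta>0$, let $M_\eta\geq1$ be the smallest constant such that
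\begin{equation}\label{eq:M}
\begin{aligned}
\|\Delta_kX(t)\|_{L^\infty}&\leq M_\eta2^{k(1/2+\eta)},\\
\big\|S_l\,{:}\bar X_k(t,\cdot+h)\otimes\bar X_k(s){:}\big\|_{L^\infty}&\leq M_\eta2^{k(1+\eta)}2^{-(k-l)/2}
\end{aligned}
\end{equation}
for all $k,l\geq0$, all $s,t\in[0,T]$ and all $h\in\T^d$. The colons indicate that the expectation has been subtracted.

\begin{lemma}\label{lem:gauss}
All moments of $M_\eta$ are finite, with bounds that depend on $\sigma$ only through the constant in Assumption \ref{assump}.
\end{lemma}

\begin{proof}
The Fourier modes of $X$ are independent up to conjugation, and the mode $\zeta$ has variance of order $|\zeta|^{1-d}$. Hence $\Delta_kX(t,x)$ has variance of order $2^k$. In the second line of \eqref{eq:M} we may assume $l\leq k+8$. At a fixed point, the field there has variance of order
\[
2^{ld}\,2^{kd}\,2^{2k(1-d)}=2^{2k}2^{-(k-l)d}.
\]
Both fields are H\"older continuous in all their variables, and the moments of the H\"older constants are of order $2^{Ck}$. It thus suffices to take the supremum over a grid with $2^{C'k}$ points. Since all moments are equivalent in a fixed Wiener chaos, the $P$-th moment of this supremum is larger only by a factor $2^{C'k/P}$. We choose $P$ large and sum over $l$ and $k$.
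\end{proof}

By power counting, the sum over $k$ of the following terms diverges logarithmically. It converges because $\A$ is odd and the covariance is even.

\begin{proposition}\label{prop:operator}
For all $1\leq p,q\leq\infty$, all $k,l,n\geq0$ and all $w$,
\begin{equation}\label{eq:operator}
\big\|\Delta_l\Pi_{k,n}\big(X,\K(w\prec X)\big)\big\|_{p,q}\lesssim M_\eta^22^{2\eta k}\sum_{m\leq k}2^{-(k-l\vee m)/2}\|\Delta_mw\|_{p,q}.
\end{equation}
More precisely, the contribution of $\Delta_mw$ is bounded by the $m$-th summand.
\end{proposition}

\begin{proof}
Put $w_m=\Delta_mw$, so that $w\prec X=\sum_mw_m\sum_{i\geq m+3}\Delta_iX$. By Lemma \ref{lem:kernel} i), only $i\leq k+3$, and hence only $m\leq k$, can contribute. If $m>k-10$, the claim follows from the first line of \eqref{eq:M} and Lemma \ref{lem:schauder}.

Let $m\leq k-10$. Then both occurrences of $X$ may be replaced by $\bar X_k$. Componentwise, the contribution of $w_m$ before applying $\Delta_l$ is
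\[
\int_0^t\iint\nu_{t-s}(y,y')\,\bar X_k(t,x-y)\,\bar X_k(s,x-y')\,w_m(s,x-y')\dd y\dd y'\dd s .
\]
Here $\nu_\tau$ is obtained by applying $e^{\tau\Delta}\A$ to the second variable of $\nu$. By Lemma \ref{lem:kernel},
\[
\iint(1+2^k|y'|)|\nu_\tau(y,y')|\dd y\dd y'\lesssim2^ke^{-c_04^k\tau},
\]
and $\hat\nu_\tau(\zeta,-\zeta)$ is odd in $\zeta$.

We replace $w_m(s,x-y')$ by $w_m(s,x)$. In $L^q$ the two differ by at most a constant times $2^m|y'|\,\|w_m(s)\|_{L^q}$. By Young's inequality in time, the error is thus of order $M_\eta^22^{2\eta k}2^{m-k}\|w_m\|_{p,q}$, which is admissible.

What remains is $\int_0^tw_m(s,x)Q(t,s,x)\dd s$, where
\[
Q(t,s,x)=\iint\nu_{t-s}(y,y')\,\bar X_k(t,x-y)\,\bar X_k(s,x-y')\dd y\dd y' .
\]
The expectation of $Q$ is the sum over $\zeta\in\Z^d$ of $\hat\nu_{t-s}(\zeta,-\zeta)$ times an even function of $\zeta$, so it vanishes. The product in $Q$ may therefore be replaced by its centred version, and \eqref{eq:M} gives
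\[
\|S_{l'}Q(t,s)\|_{L^\infty}\lesssim M_\eta2^{\eta k}\,4^ke^{-c_04^k(t-s)}\,2^{-(k-l')/2}.
\]
Since $\Delta_l(w_mQ)=\Delta_l(w_mS_{l'}Q)$ for $l'=l\vee m+3$, another application of Young's inequality concludes the proof.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{theorem}\label{thm:unique}
Fix a realization of $X$ for which $M_\eta<\infty$ for all $\eta>0$; almost every realization has this property. Let $u_0\in\C^{-1/2-}$ and $r>1/8$. Then any two solutions of rate $r$ on $[0,T]$ with initial condition $u_0$ agree for almost all times.
\end{theorem}

\begin{proof}
We may assume $r\leq1/2$. Let $u$ and $\bar u$ be two solutions, and put
\[
w=u-\bar u,\qquad b=u+\bar u=2X+v .
\]
Constants may depend on $u$, $\bar u$ and the realization. For every $n\geq1$ we have
\begin{equation}\label{eq:diff}
w=\K(J_nw\,J_nb)+E_n-\bar E_n .
\end{equation}

\textit{Step 1:} We derive a first gain of regularity. By \eqref{eq:moll}, $\|J_nu\|_\infty\lesssim2^{n(1/2+\eta)}$. We use Definition \ref{def:rate} with $n=j\vee1$, Lemma \ref{lem:schauder}, and the fact that $H\in B_2^{1/2-}$. This gives $u-X\in B_2^{0-}$, and the same holds for $\bar u$. Hence $w,v\in B^{0-}_2$. Both also lie in $B_\infty^{-1/2-}$, so H\"older's inequality shows that
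\begin{equation}\label{eq:v}
v\in B_p^{-1/2+1/p-},\qquad2\leq p\leq\infty .
\end{equation}

\textit{Step 2:} We prove that $w\in B_2^{1/2-}$. Suppose that $w\in B_2^{1/2-y-}$ for some $y\in[0,1/2]$. By Step 1 this is true for $y=1/2$. Let $n\geq j$. We measure $w$ in $L^2$ and $b$ in $L^\infty$. Up to factors $2^{\eta n}$, the $j$-th blocks of the two paraproducts in $J_nw\,J_nb$ are then of order $2^{j/2}$. The resonant term is of order
\[
\sum_k(1\wedge2^{n-k})^22^{ky},
\]
that is, of order $2^{ny}$. Thus \eqref{eq:diff}, Lemma \ref{lem:schauder} and \eqref{eq:rate} yield
\[
\|\Delta_jw\|_2\lesssim2^{\eta n}\big(2^{-j/2}+2^{ny-j}+2^{-r(n-j)}\big)
\]
for every $\eta>0$. We let $n$ be the smallest positive integer with $n\geq j(1+r)/(y+r)$. This balances the last two terms, and we obtain $w\in B_2^{1/2-(y'\vee0)-}$ with
\[
y'=\frac{(1+r)y}{y+r}-\frac12 .
\]
Since $y+r\leq1$,
\[
y-y'=\frac{(y-1/4)^2+(r-1/8)/2}{y+r}\geq\frac{r-1/8}{2}>0 .
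\]
After finitely many repetitions we reach $y=0$.

\textit{Step 3:} We prove that $w$ is modelled on the noise, in the sense that
\[
w^\sharp:=w-2\K(w\prec X)\in B_2^{3/4-}.
\]
By \eqref{eq:diff}, the difference $w^\sharp-(E_n-\bar E_n)$ is the image under $\K$ of
\[
2(J_nw\prec J_nX-w\prec X)+J_nw\prec J_nv+J_nb\prec J_nw+J_nw\circ J_nb .
\]
Interpolation gives $w\in B_4^{0-}$, and $v\in B_4^{-1/4-}$ by \eqref{eq:v}. Up to factors $2^{\eta n}$, the $j$-th blocks of the four terms are thus bounded in $L^2$ by $2^{j/2}2^{j-n}$, $2^{j/4}$, $1$ and $1$. We choose $n=9j+1$, so that the defects are of order $2^{\eta n}2^{-j}$. The claim follows from Lemma \ref{lem:schauder}.

\textit{Step 4:} We remove the mollifier. We have
\[
\Pi_{k,n}(w,b)=\Pi_{k,n}(w,v)+2\Pi_{k,n}(w^\sharp,X)+4\Pi_{k,n}\big(X,\K(w\prec X)\big).
\]
Fix $j$. By Steps 1 to 3 and Proposition \ref{prop:operator}, the $j$-th block of each term is bounded in $L^1$ by $C_j2^{-k/5}$, uniformly over $n\geq0$. Hence the series defining $\Delta_j(w\circ b)$ converges in $L^1$, and
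\[
\Delta_j(w\circ b-J_nw\circ J_nb)=\sum_k2^{-(n-k)_+}\Delta_j\Pi_{k,n}(w,b)\longrightarrow0
\]
as $n\to\infty$. The paraproducts converge blockwise as well, and the defects tend to zero. Therefore
\begin{equation}\label{eq:exact}
w^\sharp=\K\Big(w\prec v+b\prec w+w\circ v+2\,w^\sharp\circ X+4\,X\circ\K(w\prec X)\Big).
\end{equation}

\textit{Step 5:} We conclude by a linear estimate. Let $\theta=1/(8D)$ and $\eta=\theta/4$, and define $p_\pm$ by $1/p_\pm=1/2\pm\theta$. Suppose that $w$ vanishes on $[0,t_0]$ for some $t_0\geq0$, and take all norms on $[0,t_0+\tau]$. The quantity
\[
\mathcal N=\|w\|_{B_2^{1/2-2\eta}}+\|w\|_{B_{p_-}^{\eta}}+\|w^\sharp\|_{B_2^{1/2+2\eta}}
\]
is finite by Steps 2 and 3 and interpolation with $B_\infty^{-1/2-}$. By \eqref{eq:v} we have $v\in B_{1/\theta}^{-1/2+3\eta}$. H\"older's inequality and Proposition \ref{prop:operator} now bound each of the following norms by a constant times $\mathcal N$:
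\begin{gather*}
\|w\prec X\|_{B_2^{-1/2-\eta}},\qquad\|w\prec v\|_{B_2^{-1/2+3\eta}},\qquad\|b\prec w\|_{B_2^{-3\eta}},\\
\|w\circ v\|_{p_+},\qquad\|w^\sharp\circ X\|_2,\qquad\|X\circ\K(w\prec X)\|_{B_2^{-2\eta}}.
\end{gather*}
For $w\prec v$ we used $w\in L^{p_-}$. For $w\circ v$ we used $w\in B_2^{1/2-2\eta}$, so that the sum of the two regularities is $\eta>0$.

In Lemma \ref{lem:schauder}, passing from $L^{p_+}$ to $L^2$, or from $L^2$ to $L^{p_-}$, costs $D\theta=1/8$ derivatives. Hence $\K(w\prec X)$ is controlled in $B_2^{1/2-\eta}\cap B_{p_-}^{3/8-\eta}$. By \eqref{eq:exact}, $w^\sharp$ is controlled in $B_2^{1/2+3\eta}\cap B_{p_-}^{3/8}$. Each of these exponents exceeds the corresponding one in $\mathcal N$ by at least $\eta$. All the terms above vanish on $[0,t_0]$, so the second part of Lemma \ref{lem:schauder} gives
\[
\mathcal N\leq C\tau^{\eta/2}\mathcal N,
\]
with $C$ independent of $t_0$ and $\tau$. Thus $w$ vanishes on $[0,t_0+\tau]$ for some $\tau>0$ independent of $t_0$. Starting from $t_0=0$ and iterating, we obtain $w=0$.
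\end{proof}

\section{Existence}\label{sec:exist}

In this section $T\leq1$. Let $\vartheta$ be a real, even, bounded and compactly supported function, which is continuous at the origin with $\vartheta(0)=1$. We put $\sigma^N(\zeta)=\vartheta(\zeta/N)\sigma(\zeta)$. These multipliers satisfy Assumption \ref{assump} uniformly over $N$.

\begin{theorem}\label{thm:exist}
Let $u_0\in\C^{-1/2-}$ and $0<r<1/2$. There exist a stopping time $\tau>0$ and an adapted process $u$ which is almost surely a solution of rate $r$ on $[0,\tau]$. As $N\to\infty$, the classical solutions of \eqref{eq:spde} with $\sigma^N$ in place of $\sigma$ converge to $u$ in probability, uniformly on $[0,\tau]$ as distributions.
\end{theorem}

The proof consists of a stochastic and an analytic lemma. We put
\[
X_1=X,\qquad X_2=\K(X^2),\qquad X_3=2\K(XX_2),\qquad F_0=\K(X_2^2+2X\circ X_3),
\]
where products are expanded by Bony's decomposition and $\K$ is applied term by term.

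\begin{lemma}\label{lem:trees}
Almost surely, $X_2\in B_\infty^{0-}$, $X_3\in B_\infty^{1/2-}$ and $F_0\in B_\infty^{1-}$. These objects are the limits in probability, in these spaces, of those built from $\sigma^N$. Furthermore, for $a,b\geq1$ with $a+b\leq4$ and every $\eta>0$,
\begin{equation}\label{eq:trees}
\|\Delta_l\K\Pi_{k,n}(X_a,X_b)\|_\infty\lesssim2^{\eta(k+n)}\,2^{l(1-(a+b)/2)}\,2^{-(k-l)/2},
\end{equation}
uniformly over all $k,l,n\geq0$, with a constant that has finite moments of all orders.
\end{lemma}

\begin{proof}
We first work with $\sigma^N$ and prove bounds which are uniform over $N$. We argue by induction over $a+b$. For $a+b=2,3,4$, the bound \eqref{eq:trees} with $n=0$ and the usual bounds on paraproducts give the asserted regularity of $X_2$, $X_3$ and $F_0$, respectively.

Fix $k,l,n$ with $l\leq k+3$, and abbreviate
\[
\Pi=\Pi_{k,n},\qquad\mathsf P=\Delta_l\K\Pi,\qquad\rho=2^{-(k-l)/2}.
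\]
The expectation of $\Pi(X_a,X_b)$ is constant in space, so $\mathsf P(X_a,X_b)(t,x)$ is centred. The Gaussian Poincar\'e inequality \cite{Pis86} bounds the $L^P(\Omega)$ norm of a centred functional by $C_P$ times the $L^P(\Omega)$ norm of the length of its Malliavin derivative. It is therefore enough to bound the derivative of $\mathsf P(X_a,X_b)$ in a direction $h$ with $\|h\|_2\leq1$, uniformly over $h$. Indeed, $\mathsf P(X_a,X_b)$ is Lipschitz in $(t,x)$ with a constant of order $2^{Ck}$. The supremum over $(t,x)$, and then over $k,l,n$, is thus handled as in Lemma \ref{lem:gauss}.

We write $\|\cdot\|_{[\mu]}=\|\cdot\|_{D/\mu}$ for the space-time norm of index $\mu$. The symbol $\lessapprox$ denotes a bound which holds, for every $\eta>0$, up to a factor $2^{\eta k}$ and a random constant with all moments. In bounds on a block $\Delta_j$ the factor is $2^{\eta j}$. The derivatives of $X$, $X_2$ and $X_3$ are
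\[
Y=\int_0^\cdot e^{(\cdot-s)\Delta}\sigma h(s)\dd s,\qquad X_2'=2\K(XY),\qquad X_3'=2\K(XX_2'+X_2Y).
\]
As in Lemma \ref{lem:schauder}, and since $D/2\geq3/2$,
\[
\|\Delta_jY\|_{[\mu]}\lesssim2^{j(1/2-\mu)},\qquad0\leq\mu\leq3/2 .
\]

\textit{Step 1:} Let $a+b=2$. We have $\|\Pi(X,Y)\|_{[3/2]}\lessapprox2^{-k/2}$. Lemma \ref{lem:schauder} gives
\[
\|\mathsf P(X,Y)\|_{[\mu]}\lessapprox2^{-l\mu}\rho,\qquad\mu\leq3/2 ,
\]
and the case $\mu=0$ is the desired bound. Summing over $k$ and adding the paraproducts, we also find that $X_2'=2\K(Y\prec X)+Z_2$ with
\[
\|\Delta_jZ_2\|_{[\mu]}\lessapprox2^{-j\mu}\quad(\mu\leq3/2),\qquad\|\Delta_jX_2'\|_{[\mu]}\lessapprox2^{-j\mu}\quad(\mu\leq1/2).
\]

\textit{Step 2:} Let $a+b=3$. In the norm $\|\cdot\|_{[1]}$, both $\Pi(Y,X_2)$ and $\Pi(X,Z_2)$ are $\lessapprox2^{-k/2}$. By Proposition \ref{prop:operator}, so is the contribution to $\Delta_l\Pi(X,\K(Y\prec X))$ of the blocks $\Delta_mY$ with $m\geq l$. The contribution of those with $m<l$ is $\lessapprox2^{l(1/2-\mu)}\rho$ in the norm $\|\cdot\|_{[\mu]}$, for every $\mu\leq1/2$. By Lemma \ref{lem:schauder},
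\[
\|\mathsf P(Y,X_2)\|_{[\mu]}+\|\mathsf P(X,X_2')\|_{[\mu]}\lessapprox2^{-l(1/2+\mu)}\rho,\qquad\mu\leq1/2 .
\]
Again $\mu=0$ is the desired bound. The blocks of $X\prec X_2'$, $Y\prec X_2$ and $X_2\prec Y$ are $\lessapprox1$ in $\|\cdot\|_{[1/2]}$. Consequently,
\[
X_3'=2\K(X_2'\prec X)+Z_3,\qquad\|\Delta_jZ_3\|_{[1/2]}\lessapprox2^{-j}.
\]

\textit{Step 3:} Let $a+b=4$. In the norm $\|\cdot\|_{[1/2]}$, the terms $\Pi(X_2,X_2')$, $\Pi(Y,X_3)$ and $\Pi(X,Z_3)$ are $\lessapprox2^{-k/2}$. So is the contribution to $\Delta_l\Pi(X,\K(X_2'\prec X))$ of the blocks $\Delta_mX_2'$ with $m\geq l$. The contribution of those with $m<l$ is $\lessapprox\rho$ in $L^\infty$. By Lemma \ref{lem:schauder}, the derivative of $\mathsf P(X_a,X_b)$ is $\lessapprox2^{-l}\rho$ in $L^\infty$, as required.

It remains to let $N\to\infty$. Each block of $X$ converges. Each block of $X_2$, $X_3$ and $F_0$ is a series of continuous bilinear expressions in finitely many blocks of the preceding objects, and \eqref{eq:trees} dominates this series. By induction all blocks converge in every $L^P(\Omega;L^\infty)$, and the bounds pass to the limit. As they hold for every $\eta>0$, the convergence takes place in the asserted spaces.
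\end{proof}

We state the analytic lemma with general data $g$ and $F$, since we need it again in Section \ref{sec:nonunique}.

\begin{lemma}\label{lem:fixed}
Let $0<r<\gamma-1/2<\beta<1/2$, and let $\eta>0$ be small enough in terms of these numbers. Let $u_0\in\C^{-1/2-}$, $g\in B_\infty^\beta$ and $F\in B_\infty^\gamma$, and suppose that
\[
M_\eta+\|X_2\|_{B_\infty^{-\eta}}+\|u_0\|_{\C^{-1/2-\eta}}+\|g\|_{B_\infty^\beta}+\|F\|_{B_\infty^\gamma}\leq\Lambda .
\]
If $T\leq T_0(\Lambda)$, then Picard iteration yields a solution on $[0,T]$ of the system
\begin{equation}\label{eq:system}
\begin{gathered}
y=g+z,\qquad z=2\K(y\prec X)+z^\sharp,\\
z^\sharp=H+F+\K\big(2X\prec y+2X\circ z+2X_2y+y^2\big).
\end{gathered}
\end{equation}
We have $y\in B_\infty^{-1/2-}$, and the pairs $(X,z)$, $(X_2,y)$ and $(y,y)$ satisfy the bound \eqref{eq:block} in place of $(u,u)$. Moreover, for some $c>0$,
\begin{equation}\label{eq:low}
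\|\Delta_0(z-H-F)\|_\infty\leq C(\Lambda)T^c .
\end{equation}
\end{lemma}

\begin{proof}
Put $\alpha=1/2+\eta$. We write $\|\cdot\|_{\langle\mu\rangle}=\|\cdot\|_{2/\mu,\infty}$, which has index $\mu$, and
\[
|w|_\beta=\sup_{j\geq0}\ \sup_{0\leq\mu\leq\alpha+\beta}2^{j(\mu-\alpha)}\|\Delta_jw\|_{\langle\mu\rangle}.
\]
We define $|w|_\gamma$ in the same way. Then $|w|_\beta\leq|w|_\gamma$, and $|g|_\beta+|F|_\gamma+|H|_\gamma\lesssim\Lambda$. The unknown is the pair $(y,z^\sharp)$, with the norm $|y|_\beta+|z^\sharp|_\gamma$, and $z$ is defined by the second equation of \eqref{eq:system}.

H\"older's inequality and Proposition \ref{prop:operator} give the following bounds for the $l$-th block in the norm $\|\cdot\|_{\langle\mu\rangle}$. Here $\Pi=\Pi_{k,n}$, and we omit factors which are linear or quadratic in the norm of the unknown.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{l|l|l}
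\text{term}&\text{index }\mu&\text{bound}\\\hline
y\prec X&\alpha+\eta&2^{l\alpha}\\
X\prec y&\alpha+\beta&2^{l(\alpha-\beta)}\\
X_2\prec y,\ \ y\prec X_2&\alpha+\beta&2^{l\eta}\\
y\prec y&2\alpha+\beta+\eta&2^{-l\beta}\\
\Pi(X,z^\sharp)&\alpha+\gamma&2^{-k(\gamma-\alpha)}\\
\Pi(X,\K(y\prec X))&\alpha+\beta&2^{2\eta k}2^{-(k-l)\beta}\\
\Pi(X_2,y)&\alpha+\beta&2^{-k(\beta-\eta)}\\
\Pi(y,y)&2\alpha+\beta+\eta&2^{-k\beta}
\end{array}
\]
We sum the last four lines over $k\geq l-3$. For small $\eta$, every line then has the form $\|\Delta_lf\|_{\langle\mu\rangle}\lesssim2^{ls}$ with $\mu<8/5$ and $s+\mu\leq1+3\eta$. In addition, $s<1-\beta$ in the first line and $s<1-\gamma$ in all the others. By Lemma \ref{lem:schauder} and $T\leq1$,
\begin{equation}\label{eq:gain}
\|\Delta_l\K f\|_{\langle\mu'\rangle}\lesssim(4^lT)^c\,2^{l(s-1+(\mu-\mu')_+)}
\end{equation}
for all $0\leq\mu'\leq2$ and all small $c\geq0$. Hence $|\K f|_\beta\lesssim T^c$ in the first line and $|\K f|_\gamma\lesssim T^c$ in the others, for some $c>0$.

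We update $z^\sharp$ by the third equation of \eqref{eq:system}, and then $y$ by the first two. This map is the sum of a constant of size $O(\Lambda)$ and of linear and quadratic maps with norms at most $C(\Lambda)T^c$. For small $T$ it is a contraction on a ball with radius of order $\Lambda$. The bound \eqref{eq:low} is the case $l=\mu'=0$ of \eqref{eq:gain}.

Since $s+\mu-1\leq3\eta<1/2$ and $u_0\in\C^{-1/2-}$, the bound \eqref{eq:gain} also shows that $|y|_\beta$ and $|z^\sharp|_\gamma$ remain finite when $\eta$ is replaced by any smaller positive number. In particular $y\in B_\infty^{-1/2-}$, and the table is valid for all small $\eta$. Applying Lemma \ref{lem:schauder} with $\mu'=0$ to the last four lines multiplies each bound by $2^{l(\mu-1)}$. In each case the result is of order $2^{3\eta k}2^{-r(k-l)}$, which gives \eqref{eq:block}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
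Choose $\beta$ and $\gamma$ as in Lemma \ref{lem:fixed}, and apply it with $g=X_3$ and $F=F_0$. The norms of the data on $[0,t]$ are adapted, non-decreasing and left-continuous in $t$, and the Picard iteration is causal. We thus obtain an adapted solution up to a positive stopping time $\tau$, which we choose so that the contraction holds with room to spare. Put $u=X+X_2+y$. Expanding $u^2$ shows that \eqref{eq:system} implies \eqref{eq:bony}. Moreover, with $\Pi=\Pi_{k,n}$,
\begin{multline}\label{eq:expand}
\Pi(u,u)=\Pi(X,X)+2\Pi(X,X_2)+\Pi(X_2,X_2)\\+2\Pi(X,g)+2\Pi(X,z)+2\Pi(X_2,y)+\Pi(y,y).
\end{multline}
Lemmas \ref{lem:trees} and \ref{lem:fixed} give \eqref{eq:block}, and Lemma \ref{lem:criterion} shows that $u$ has rate $r$.

For $\sigma^N$, the processes $X$ and $X_2$ are bounded and $y\in L^p([0,\tau];L^\infty)$ for some $p>2$. All products are then classical, and the construction gives the classical mild solution. As $N\to\infty$, the constant, linear and quadratic parts of the fixed point map converge in norm, in probability. Indeed, they converge block by block, and the bounds hold with a smaller $\eta$. Hence the fixed points converge.
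\end{proof}

Note that the process $u$ does not depend on the mollifier $\varphi$. By Theorem \ref{thm:unique}, every solution of rate larger than $1/8$, for any admissible $\varphi$, agrees with $u$ on their common time interval.

\section{Non-uniqueness at the threshold}\label{sec:nonunique}

\begin{theorem}\label{thm:nonunique}
Consider the stochastic Burgers equation, that is, $d=m=1$, $\A=\partial_x$ and $\sigma=\sqrt2\,\partial_x$. Let $u_0\in\C^{-1/2-}$ and $\varepsilon>0$. There exist a stopping time $\tau>0$ and two adapted solutions of rate $1/8$ on $[0,\tau]$, with initial condition $u_0$, which differ with probability at least $1-\varepsilon$.
\end{theorem}

\begin{proof}
We use Lemma \ref{lem:fixed} with $r=1/8$, $\beta=1/5$, $\gamma=2/3$ and a fixed admissible $\eta\leq1/50$. We will choose a constant $M_0$, then a time $T\leq1$, and then an integer $k_1\geq20$. Put $k_0=0$ and $k_i=3^{i-1}k_1$ for $i\geq1$. All processes are extended by zero to negative times.

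\textit{Step 1:} We construct the chain. Let $\psi$ be a smooth probability density supported in $[0,1]$, let $\psi_i=4^{k_i}\psi(4^{k_i}\cdot)$, and let $*$ denote convolution in time. Put
\[
Z_i=\psi_i*\Delta_{k_i}X,\qquad c_i(t)=\E\big[Z_i(t,x)X(t,x)\big].
\]
For $0\leq s\leq t$, the covariance of the mode $\zeta$ of $X$ at the times $t-s$ and $t$ is a fixed positive multiple of $e^{-\zeta^2s}-e^{-\zeta^2(2t-s)}$. Hence $c_i=\lim_{t\to\infty}c_i(t)$ is comparable to $2^{k_i}$, and
\[
|c_i(t)/c_i-1|\lesssim\exp(-4^{k_i-1}t)\qquad\text{for }t\geq4^{-k_i}.
\]
Let $\theta\colon\R\to[0,1]$ be smooth, with $\theta=0$ on $(-\infty,T/2]$ and $\theta(T)=1$. Starting from $w_0=\theta(t)\cos x$, we define for $i\geq1$
\[
a_i=\tfrac12\partial_x^{-1}(\partial_t-\partial_x^2)w_{i-1},\qquad w_i=c_i^{-1}(\psi_i*a_i)Z_i .
\]
These processes are smooth and adapted, and they vanish for $t\leq T/2$. The frequencies of $w_i$, and hence those of $a_{i+1}$, lie between $2^{k_i-2}$ and $2^{k_i+2}$. By construction,
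\begin{equation}\label{eq:chain}
2\K a_i=w_{i-1}.
\end{equation}

Let $A_i=\|a_i\|_\infty+4^{-k_{i-1}}\|\partial_ta_i\|_\infty$. Letting the time derivatives fall on $\psi_i$, we get
\[
\|\partial_t^Nw_i\|_\infty\lesssim M_\eta\,4^{Nk_i}\,2^{k_i(\eta-1/2)}A_i,\qquad N=0,1,2 .
\]
Thus $A_{i+1}\leq CM_\eta2^{k_i(1/2+\eta)}A_i$, while $A_1\leq C_T$. Since $k_1+\dots+k_{i-1}=(k_i-k_1)/2$, it follows that
\begin{equation}\label{eq:Ai}
A_i\leq C_T(CM_\eta)^{i-1}2^{(k_i-k_1)(1/4+\eta/2)}.
\end{equation}
This holds for every $\eta>0$. Almost surely we therefore have $A_i\lesssim2^{k_i(1/4+\eta')}$ for all $\eta'>0$, and $W=\sum_{i\geq0}w_i$ belongs to $B_\infty^{1/4-}$.

\textit{Step 2:} We compute the flux created by $w_i$, $i\geq1$. The term $\Pi_{k,n}(X,w_i)$ vanishes unless $|k-k_i|\leq5$. Let $\mathcal G_i$ be generated by the modes of $X$ with $|\zeta|\leq2^{k_{i-1}+2}$, at all times. Then $a_i$ is $\mathcal G_i$-measurable. On the other hand, $Z_i$ and the modes of $X$ which enter $\Pi_{k,n}(X,w_i)$ are independent of $\mathcal G_i$. We split
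\[
\Pi_{k,n}(X,w_i)=m_{i,k,n}+f_{i,k,n},\qquad m_{i,k,n}=\E\big[\Pi_{k,n}(X,w_i)\,\big|\,\mathcal G_i\big].
\]

The mean $m_{i,k,n}$ is a time-dependent Fourier multiplier applied to $\psi_i*a_i$. It has no frequencies other than those of $a_i$, and $\|m_{i,k,n}\|_\infty\lesssim A_i$ by Lemma \ref{lem:kernel}. The paraproducts of $w_i$ with the blocks of $X$ near $k_i$ do not charge these frequencies. Hence $\sum_km_{i,k,0}=(\psi_i*a_i)\,c_i(t)/c_i$, and for $k_1$ large in terms of $T$,
\begin{equation}\label{eq:mean}
\Big\|\sum_km_{i,k,0}-a_i\Big\|_\infty\lesssim4^{k_{i-1}-k_i}A_i .
\end{equation}

Conditionally on $\mathcal G_i$, the variable $\Delta_lf_{i,k,n}(t,x)$ belongs to the second Wiener chaos. It is $c_i^{-1}$ times an average of centred products of two Gaussian fields at frequency $2^{k_i}$. These are tested against a $\mathcal G_i$-measurable function whose $L^2$ norm is of order $2^{l/2}A_i$. All modes of $X$ have bounded variance, so by Plancherel's identity the conditional variance is of order $c_i^{-2}2^{k_i}2^lA_i^2$, that is, of order $2^{l-k_i}A_i^2$. By the equivalence of moments, for every $P<\infty$ and $\eta'>0$,
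\begin{equation}\label{eq:fluct}
\|\Delta_lf_{i,k,n}\|_P\leq M'_{P,\eta'}\,2^{\eta'(k_i+n)}\,2^{-(k_i-l)/2}A_i
\end{equation}
for all $i,k,l,n$. The expectation of $M'_{P,\eta'}$ is bounded uniformly over $T$ and $k_1$. Now put
\[
G=X\circ w_0+\sum_{i\geq1}(X\circ w_i-a_i).
\]
By \eqref{eq:Ai}, \eqref{eq:mean} and \eqref{eq:fluct}, we have $G\in B_P^{-1/4-}$ for all $P<\infty$. Hence $\K G\in B_\infty^{3/4-}$.

\textit{Step 3:} We build the two solutions. Let $\bar u=X+X_2+\bar y$ be given by Lemma \ref{lem:fixed} with $g=X_3$ and $F=F_0$. Let $u=X+X_2+y$ be given by the same lemma with
\[
g=X_3+W,\qquad F=F_0+2\K G .
\]
Both are adapted and exist up to a stopping time $\tau\in(0,T]$. As in Theorem \ref{thm:exist}, $\bar u$ has rate $1/8$. By \eqref{eq:chain} we have, block by block,
\[
2\sum_k\K R_k(X,W)=2\K G+2\sum_{i\geq1}\K a_i=2\K G+W .
\]
Together with \eqref{eq:system}, this shows that $u$ satisfies \eqref{eq:bony}.

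In view of \eqref{eq:expand}, it remains to check \eqref{eq:block} for the pair $(X,W)$. The terms $w_0$ and $w_1$ only affect the constant. For $i\geq2$, the mean $m_{i,k,n}$ contributes only if $l=k_{i-1}+O(1)$ and $k=3l+O(1)$. In that case
\[
\|\Delta_l\K m_{i,k,n}\|_\infty\lesssim2^{-l}\,2^{k(1/4+\eta')}\lesssim2^{\eta'k}\,2^{-(k-l)/8}.
\]
By \eqref{eq:fluct} with large $P$ and Lemma \ref{lem:schauder}, the fluctuations satisfy \eqref{eq:block} even with $r=1/4$. By Lemma \ref{lem:criterion}, $u$ is a solution of rate $1/8$.

\textit{Step 4:} We show that $u\neq\bar u$. Choose $M_0$, independent of $T$ and $k_1$, such that with probability at least $1-\varepsilon$ the quantities $M_\eta$, $M'_{100,\eta}$, $\|X_2\|_{B_\infty^{-\eta}}$, $\|X_3\|_{B_\infty^{\beta}}$ and $\|F_0\|_{B_\infty^{\gamma}}$ are at most $M_0$. We work on this event. If $k_1$ is large in terms of $M_0$ and $T$, then \eqref{eq:Ai} gives $A_i\leq2^{k_i(1/4+\eta)}$ for all $i\geq1$. By Steps 1 and 2,
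\[
\|W\|_{B_\infty^{1/5}}+\|G\|_{B_{100}^{-1/4-2\eta}}+\|\K G\|_{B_\infty^{2/3}}\leq C(M_0),
\]
uniformly over $T$. Hence $\tau=T$ if $T$ is small in terms of $M_0$ and $u_0$. We have $u-\bar u=W+z-\bar z$ and $\Delta_0W=w_0$. By \eqref{eq:low} and Lemma \ref{lem:schauder},
\[
\|\Delta_0(u-\bar u)-w_0\|_\infty\leq C(M_0,u_0)\,T^c .
\]
Since $\|w_0\|_\infty=1$, the two solutions differ once $T$ is small enough.
\end{proof}

\section{A note on energy solutions}\label{sec:energy}

We finally translate Theorem \ref{thm:unique} into the language of martingale problems. Let $u$ be a continuous, distribution-valued process on $[0,T]$ with paths in $B_\infty^{-1/2-}$, and put
\[
N^n_t=\int_0^t\A\big((J_nu_s)^2\big)\dd s .
\]
We call $u$ a \textit{martingale solution of rate $r$} if there is a continuous process $N$ with $N_0=0$ such that the following two conditions hold.
\begin{itemize}\itemsep3pt
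\item[i)] The process $B_t=u_t-u_0-\int_0^t\Delta u_s\dd s-N_t$ is a Wiener process with covariance $\sigma\sigma^*$ with respect to the filtration of $u$.
\item[ii)] The Fourier coefficients of $U^n=N-N^n$ satisfy $\hat U^n(0)=0$ and, for $s\leq t$ and $0<|\zeta|\leq2^{n+1}$,
\begin{equation}\label{eq:energy}
\E\big|\hat U^n_t(\zeta)-\hat U^n_s(\zeta)\big|^2\lesssim(t-s)\,|\zeta|^{2-d}\,(2^{-n}|\zeta|)^{2r}.
\end{equation}
\end{itemize}

\begin{proposition}\label{prop:martingale}
A martingale solution of rate $r>1/8$ is a measurable function of $(u_0,B)$, and its law is determined by the law of $u_0$.
\end{proposition}

\begin{proof}
Let $X$ be the stochastic convolution of $B$, which has the law considered above. By Duhamel's formula,
\[
\hat E_n(t,\zeta)=e^{-|\zeta|^2t}\hat U^n_t(\zeta)+\int_0^t|\zeta|^2e^{-|\zeta|^2(t-s)}\big(\hat U^n_t(\zeta)-\hat U^n_s(\zeta)\big)\dd s .
\]
By \eqref{eq:energy}, the second moment of this expression is of order $|\zeta|^{-d}(2^{-n}|\zeta|)^{2r}$. Hence $\E\|\Delta_jE_n\|_2^2\lesssim2^{-2r(n-j)}$ for $j\leq n$. We multiply by $2^{2r(n-j)-2\eta n}$ and sum over $j$ and $n$. This shows that \eqref{eq:rate} holds almost surely.

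By i), $B$ is independent of $u_0$. For two martingale solutions with the same initial law, the pairs $(u_0,B)$ thus have the same law. As in the argument of Yamada and Watanabe, we realize both solutions over the same pair $(u_0,B)$, conditionally independently. By Theorem \ref{thm:unique} they coincide, which gives both assertions.
\end{proof}

The same proof applies if \eqref{eq:energy} only holds for $U^n$ stopped along a localizing sequence, with a constant that depends on the stopping time.

Now consider the stochastic Burgers equation on $\T$. An energy solution in the sense of Gon\c{c}alves and Jara \cite{GJ14} is a continuous process $u$ such that each $u_t$ is a white noise, condition i) holds, and
\begin{equation}\label{eq:GJ}
\E\big|(N_t-N_s)(f)-(N^\epsilon_t-N^\epsilon_s)(f)\big|^2\lesssim\epsilon\,(t-s)\,\|\partial_xf\|_{L^2}^2
\end{equation}
for all smooth $f$ and all $\epsilon\in(0,1]$. Here $N^\epsilon$ is defined like $N^n$, with the mollifier at scale $\epsilon$.

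\begin{corollary}\label{cor:GJ}
Energy solutions in this sense are unique in law, and they are measurable functions of the initial condition and the noise.
\end{corollary}

\begin{proof}
The bound \eqref{eq:GJ} gives \eqref{eq:energy} with $r=1/2$, so we only have to check the regularity of the paths. Since $u_t$ is a white noise,
\[
\E|(N^\epsilon_t-N^\epsilon_s)(f)|^2\lesssim(t-s)^2\epsilon^{-2}\|\partial_xf\|_{L^2}^2 .
\]
The choice $\epsilon=(t-s)^{1/3}$ gives $\E|(N_t-N_s)(f)|^2\lesssim(t-s)^{4/3}\|\partial_xf\|_{L^2}^2$ for $t-s\leq1$. By Kolmogorov's criterion and i), $u$ is H\"older continuous in time with values in $H^{-3}$. It thus suffices to bound $\|\Delta_ju_t\|_{L^\infty}$ on a grid of $2^{Cj}$ times. At each of them, the probability that this norm exceeds $2^{j(1/2+\eta)}$ decays faster than every power of $2^{-j}$. The Borel--Cantelli lemma gives $u\in B_\infty^{-1/2-}$, and Proposition \ref{prop:martingale} applies.
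\end{proof}

\begin{thebibliography}{99}

\bibitem{BCD11} H.~Bahouri, J.-Y.~Chemin and R.~Danchin, \textit{Fourier analysis and nonlinear partial differential equations}, Springer, 2011.

\bibitem{DS09} C.~De Lellis and L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \textit{Ann. of Math.} 170 (2009).

\bibitem{FH17} T.~Funaki and M.~Hoshino, A coupled KPZ equation, its two types of approximations and existence of global solutions, \textit{J. Funct. Anal.} 273 (2017).

\bibitem{GJ14} P.~Gon\c{c}alves and M.~Jara, Nonlinear fluctuations of weakly asymmetric interacting particle systems, \textit{Arch. Ration. Mech. Anal.} 212 (2014).

\bibitem{GPP24} L.~Gr\"afner, N.~Perkowski and S.~Popat, Energy solutions of singular SPDEs on Hilbert spaces with applications to domains with boundary conditions, preprint, 2024.

\bibitem{GIP15} M.~Gubinelli, P.~Imkeller and N.~Perkowski, Paracontrolled distributions and singular PDEs, \textit{Forum Math. Pi} 3 (2015).

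\bibitem{GuJ13} M.~Gubinelli and M.~Jara, Regularization by noise and stochastic Burgers equations, \textit{Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem{GKO24} M.~Gubinelli, H.~Koch and T.~Oh, Paracontrolled approach to the three-dimensional stochastic nonlinear wave equation with quadratic nonlinearity, \textit{J. Eur. Math. Soc.} 26 (2024).

\bibitem{GP17b} M.~Gubinelli and N.~Perkowski, Probabilistic approach to the stochastic Burgers equation, arXiv:1701.07373.

\bibitem{GP18} M.~Gubinelli and N.~Perkowski, Energy solutions of KPZ are unique, \textit{J. Amer. Math. Soc.} 31 (2018).

\bibitem{GP20} M.~Gubinelli and N.~Perkowski, The infinitesimal generator of the stochastic Burgers equation, \textit{Probab. Theory Related Fields} 178 (2020).

\bibitem{Hai13} M.~Hairer, Solving the KPZ equation, \textit{Ann. of Math.} 178 (2013).

\bibitem{Hai14} M.~Hairer, A theory of regularity structures, \textit{Invent. Math.} 198 (2014).

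\bibitem{HL17} M.~Hairer and C.~Labb\'e, The reconstruction theorem in Besov spaces, \textit{J. Funct. Anal.} 273 (2017).

\bibitem{HS24} M.~Hairer and R.~Steele, The BPHZ theorem for regularity structures via the spectral gap inequality, arXiv:2301.10081.

\bibitem{HR17} S.~Hensel and T.~Rosati, Modelled distributions of Triebel--Lizorkin type, arXiv:1709.05202.

\bibitem{HZZ23} M.~Hofmanov\'a, R.~Zhu and X.~Zhu, Global existence and non-uniqueness for 3D Navier--Stokes equations with space-time white noise, arXiv:2112.14093.

\bibitem{LOTT24} P.~Linares, F.~Otto, M.~Tempelmayr and P.~Tsatsoulis, A diagram-free approach to the stochastic estimates in regularity structures, \textit{Invent. Math.} 237 (2024).

\bibitem{MP20} J.~Martin and N.~Perkowski, A Littlewood--Paley description of modelled distributions, \textit{J. Funct. Anal.} 279 (2020).

\bibitem{Pis86} G.~Pisier, Probabilistic methods in the geometry of Banach spaces, in \textit{Probability and analysis}, Lecture Notes in Math. 1206, Springer, 1986.

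\bibitem{ZZ15} R.~Zhu and X.~Zhu, Three-dimensional Navier--Stokes equations driven by space-time white noise, \textit{J. Differential Equations} 259 (2015).

\end{thebibliography}

\end{document}
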